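\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\numberwithin{equation}{section}
\parskip=\medskipamount

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\hT}{\widehat{\mathbf T}}
\newcommand{\cu}{{\mathrm{cusp}}}
\newcommand{\fin}{{\mathrm{fin}}}
\newcommand{\ba}{\backslash}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
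\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Weyl's law without the trace formula]{Weyl's law for congruence subgroups\\ without the trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be an algebraic group over $\Q$ which is connected, simply connected and almost simple over $\Q$, and suppose that $G_\infty=G(\R)$ is not compact. Fix a maximal compact subgroup $K_\infty$ of $G_\infty$, give $X=G_\infty/K_\infty$ the metric defined by the Killing form, and put $d=\dim X$. Let $K_\fin\subset G(\A_\fin)$ be an open compact subgroup and let $\Gamma=G(\Q)\cap K_\fin$. We write $Z$ for the group of rational points of the center of $G$, a finite subgroup of $K_\infty$, and we put $Z_\Gamma=Z\cap\Gamma$. For an irreducible unitary representation $(\sigma,V_\sigma)$ of $K_\infty$, the Casimir operator $\Omega$ has discrete spectrum in
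$$H^\Gamma_\cu(\sigma)=\bigl(L^2_\cu(\Gamma\ba G_\infty)\otimes V_\sigma\bigr)^{K_\infty}.$$
Let $N^\Gamma_\cu(T,\sigma)$ count, with multiplicities, its eigenvalues of absolute value at most $T$. The space is zero unless $\sigma$ is trivial on $Z_\Gamma$. For such $\sigma$, the cuspidal part of Sarnak's conjecture \cite{Sa} predicts that
\begin{equation}\label{weyl}
\lim_{T\to\infty}\frac{N^\Gamma_\cu(T,\sigma)}{T^{d/2}}=c_\sigma(\Gamma),\qquad
c_\sigma(\Gamma)=\frac{\dim\sigma\,\vol(\Gamma\ba X)}{(4\pi)^{d/2}\,{\mathbf\Gamma}(d/2+1)},
\end{equation}
where $\mathbf\Gamma$ is Euler's function.

The upper bound in (\ref{weyl}) is due to Donnelly \cite{Do}, so the problem is to produce cusp forms. This was done by Selberg \cite{Se} for $\SL(2)$, by Miller \cite{Mi} for $\SL(3,\Z)$ and by M\"uller \cite{Mu1} for $\SL(n)$. Lindenstrauss and Venkatesh \cite{LV} treated split adjoint groups with $\sigma=1$, and Maiti \cite{Mai} extended their result to all $\sigma$. Finis and Lapid \cite{FL} obtained a remainder term for Chevalley groups and $\sigma=1$. M\"uller \cite{Mu2} proved (\ref{weyl}) under a hypothesis on $L$-functions which is known, for example, for quasi-split classical groups.

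For arbitrary $G$ and $\sigma$ there is the weak Weyl law of Labesse and M\"uller \cite[Theorem 1.1]{LM}. Suppose that $K_\fin=\prod K_p$, and let $S$ be a finite set of at least two primes. Let $d_S$ be the formal degree of the Steinberg representation of $G_S=\prod_{p\in S}G(\Q_p)$, and let $c(K_S)$ be the dimension of its space of invariants under $K_S=\prod_{p\in S}K_p$. Their theorem bounds the lower limit in (\ref{weyl}) from below by $c_\sigma(\Gamma)c_S(\Gamma)$, where
$$c_S(\Gamma)=c(K_S)\,d_S\vol(K_S).$$
The proof rests on Arthur's invariant trace formula, the trace class theorem, Langlands' description of the residual spectrum, pseudo-coefficients, and estimates for orbital integrals of the heat kernel.

We give a short proof which needs none of these, and which does not lose the factor $c_S(\Gamma)$.

\begin{theo}\label{main}
For every $K_\fin$ and every $\sigma$ trivial on $Z_\Gamma$,
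$$\liminf_{T\to\infty}\frac{N^\Gamma_\cu(T,\sigma)}{T^{d/2}}\ge c_\sigma(\Gamma).$$
In particular, the lower limit is at least $c_\sigma(\Gamma)c_S(\Gamma)$ for every $S$ as above.
\end{theo}

With Donnelly's bound we also obtain (\ref{weyl}), together with the asymptotic traces of Hecke operators (Theorem \ref{hecke}). The exact count of the cusp forms which are Steinberg at $S$, which is the subject of \cite[Theorem 4.2]{LM}, follows as Corollary \ref{steinberg}.

The starting point is the idea of Lindenstrauss and Venkatesh. A constant term is invariant under the rational points of the center of a Levi subgroup, and this ties its parameter at $\infty$ to its parameter at an auxiliary prime $p$. A polynomial $Q$ which vanishes on this relation gives operators with cuspidal image, and these lose almost nothing in Plancherel measure. The generality of this idea is pointed out in \cite{LV} and \cite{FL}. Following Miller \cite{Mi}, Lindenstrauss and Venkatesh use positivity to avoid integrating a kernel over the cusps, and so do we. Multipliers were brought in to handle general $\sigma$ by Maiti \cite{Mai}.

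What we simplify is the analysis, for which \cite{LV} and \cite{Mai} use Paley--Wiener theorems for $G_\infty$ and estimates for the Plancherel density. We work at a single generic point of the quotient and integrate only at the end, by Fatou's lemma. The non-central elements of $G(\Q)$ are disposed of by Bessel's inequality (Lemma \ref{bessel}), with no estimate for spherical functions or orbital integrals. The multipliers that we need come from Holmgren's uniqueness theorem (Lemma \ref{mult}). None of these steps depends on $G$ being split or on $\sigma$ being trivial. The density of the Plancherel measure is not used: we need a property of its support at $\infty$, and its absolute continuity at $p$.

\section{Operators with cuspidal image}

Let $Y=G(\Q)\ba G(\A)$, and let $R$ denote right translation. We give $K_\infty$ volume $1$ and $G_\infty$ the measure compatible with that of $X$. The $L^2$-norm is written $\|\cdot\|$, and $f^*(g)=\overline{f(g^{-1})}$. For $g\in G_\infty$ put $r(g)=\dist(gK_\infty,K_\infty)$. Let $e_\sigma$ be the measure $\dim\sigma\,\tr\sigma(k)\,dk$ on $K_\infty$. Let $\cH_\sigma$ be the $*$-algebra of those $f\in C_c^\infty(G_\infty)$ which are invariant under conjugation by $K_\infty$ and satisfy $f=f*e_\sigma$.

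Fix a minimal parabolic $\Q$-subgroup of $G$ and, inside it, a maximal $\Q$-torus $\bT$ containing a maximal $\Q$-split torus. Let $L$ be the lattice of all cocharacters of $\bT$ over $\C$ and let $W$ be the absolute Weyl group. Put $\hT=\Hom(L,\C^\times)$, and let $\hT^1$ be its maximal compact subgroup.

Let $\Pi_\sigma$ be the set of irreducible unitary representations $\pi$ of $G_\infty$ with $\pi(e_\sigma)\ne0$, and let $\lambda_\pi\in\Hom(L,\C)/W$ be the infinitesimal character of $\pi$. We recall two theorems of Harish-Chandra \cite[Chapters XII, XIII]{Kn}. The Plancherel measure $\mu_\infty$ is carried by constituents of representations parabolically induced from $\delta\otimes e^{i\nu}$, with $\delta$ in the discrete series and $\nu$ real. Only finitely many discrete series contain a given type of a maximal compact subgroup. For such a constituent $\lambda_\pi$ is conjugate to $\lambda_\delta+i\nu$, and by Frobenius reciprocity only finitely many $\delta$ give elements of $\Pi_\sigma$. Therefore
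\begin{equation}\label{real}
\re\lambda_\pi\ \text{ is essentially bounded on }(\Pi_\sigma,\mu_\infty).
\end{equation}

We call an essentially bounded function $b$ on $\Pi_\sigma$ a \emph{multiplier} if for every $f\in\cH_\sigma$ there is $f^b\in\cH_\sigma$ such that
$$\pi(f^b)=b(\pi)\pi(f)\quad\text{for all }\pi\in\Pi_\sigma,\qquad
\sup_{\supp f^b}r\le\sup_{\supp f}r+C_b,$$
with $C_b$ independent of $f$. The multipliers form an algebra. It is stable under complex conjugation, since we may take $f^{\bar b}=((f^*)^b)^*$.

The following lemma is a case of Arthur's multiplier theorem \cite[Theorem III.4.2]{Ar}, see also Delorme \cite{De}. We prove it directly. The equation used is a one-variable form of the wave equation of Semenov-Tian-Shansky \cite{ST}; for an earlier use of Holmgren's theorem with invariant operators see \cite{BS}.

\begin{lem}\label{mult}
For $H\in L\otimes\R$, the function $b_H(\pi)=\sum_{w\in W}e^{\lambda_\pi(wH)}$ is a multiplier.
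\end{lem}

\begin{proof}
Let $f\in\cH_\sigma$ and $t\in\R$. By (\ref{real}), $b_{tH}$ is essentially bounded, so there is $u_t\in L^2(G_\infty)$ with $\pi(u_t)=b_{tH}(\pi)\pi(f)$ for almost all $\pi$. It has the same symmetries under $K_\infty$ as $f$. Let $n=|W|$. The Harish-Chandra isomorphism gives central elements $D_j,E_j$ of the enveloping algebra, of order at most $j$, such that
$$\prod_{w\in W}\bigl(\zeta-\lambda_\pi(wH)\bigr)=\sum_{j=0}^n\pi(D_j)\zeta^{n-j},\qquad
\sum_{w\in W}\lambda_\pi(wH)^j=\pi(E_j).$$
We let them act by convolution. Since $|\lambda_\pi(wH)|\le\sum_j|\pi(D_j)|$, the Plancherel formula shows that all derivatives of $u_t$, in $t$ and along right invariant vector fields, are bounded in $L^2$ locally uniformly in $t$. Hence $u(t,g)=u_t(g)$ is smooth, and
\begin{equation}\label{pde}
\sum_{j=0}^nD_j\,\partial_t^{\,n-j}u=0,\qquad \partial_t^{\,j}u|_{t=0}=E_jf\quad(j\ge0).
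\end{equation}

Give $G_\infty$ a left invariant metric for which $G_\infty\to X$ is a Riemannian submersion. The operator in (\ref{pde}) is analytic, left invariant and of order $n$, and $D_0=1$. So there is $c>0$ such that all covectors $dt+\xi$ with $|\xi|\le c$ are non-characteristic. Let $v$ be equal to $u$ for $t\ge0$ and to $0$ for $t<0$. It solves the equation outside $\R\times\supp f$. Given $(t_0,g_0)\in\supp v$, let $(t_1,g_1)$ be a point of $\supp v$ at which the smooth function
$$\Phi(t,g)=t+c\sqrt{1+\dist(gK_\infty,g_0K_\infty)^2}$$
is smallest. By Holmgren's theorem \cite[Theorem 8.6.5]{Ho}, a distribution solution of a linear analytic equation which vanishes on one side of a non-characteristic hypersurface vanishes near it. Hence $g_1\in\supp f$. Since $\Phi(t_1,g_1)\le t_0+c$, we get $r(g_0)\le r(g_1)+1+t_0/c$.

Thus $u_t\in\cH_\sigma$ for $t\ge0$, with the required bound on its support, and we may apply any $\pi\in\Pi_\sigma$ to (\ref{pde}). We find that $\pi(u_t)$ and $b_{tH}(\pi)\pi(f)$ solve the same ordinary differential equation with the same initial values. So they are equal, and we take $t=1$.
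\end{proof}

Now fix $\phi\in C_c^\infty(G(\A_\fin))$. Infinitely many primes split completely in a splitting field of $\bT$. Choose such a prime $p$, so large that $G$ and $\bT$ have good reduction at $p$ and that $\phi=e_p\otimes\phi^p$. Here $e_p$ is the characteristic function of $G(\Z_p)$, to which we give volume $1$, and $\phi^p$ is a function on the group $G(\A^p_\fin)$ of finite ad\`elic points away from $p$.

We identify $s\in\hT$ with the unramified character of $\bT(\Q_p)$ which sends $\eta(p)$ to $s(\eta)$ for $\eta\in L$. An element $h$ of the spherical Hecke algebra of $G(\Q_p)$ acts on the spherical vector of the normalized principal series of $s$ by a scalar $\hat h(s)$. By Satake's theorem \cite[Theorem 4.1]{Ca}, $h\mapsto\hat h$ is an isomorphism onto $\C[\hT]^W$. By Macdonald's theorem \cite[Chapter V]{Mac}, $\|h\|^2=\int_{\hT^1}|\hat h|^2d\mu_p$ for a probability measure $\mu_p$ which is absolutely continuous with respect to Haar measure.

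The same algebra acts at the real place. Define $z_\pi\in\hT/W$ by $z_\pi(\eta)=p^{\lambda_\pi(\eta)}$. The orbit sums $z\mapsto\sum_wz(w\eta)$ span $\C[\hT]^W$. So Lemma \ref{mult}, with $H=(\log p)\eta$, shows that $\pi\mapsto\beta(z_\pi)$ is a multiplier for every $\beta\in\C[\hT]^W$. Let $\cA$ be the algebra of functions of $(z,s)\in\hT\times\hT$ generated by all $\beta(z)$, $\overline{\beta(z)}$ and $\beta(s)$. For $q=\sum_ib_i(z)\hat h_i(s)\in\cA$ and $f\in\cH_\sigma$ we put
$$f^q=\sum_if^{b_i}\otimes h_i\in C_c^\infty(G_\infty\times G(\Q_p)).$$
By (\ref{real}), almost all $z_\pi$ lie in a fixed compact set $B\subset\hT$. Hence
\begin{equation}\label{norm}
\|f^q\|^2=\iint|q(z_\pi,s)|^2\,\|\pi(f)\|_{\mathrm{HS}}^2\,d\mu_p(s)\,d\mu_\infty(\pi)
\le\|f\|^2\sup_{z\in B}\int|q(z,s)|^2d\mu_p(s).
\end{equation}
In particular $f^q$ does not depend on the expression chosen for $q$.

For each of the finitely many proper standard parabolic $\Q$-subgroups $P=MN$, with $\bT\subset M$, choose a non-zero $\Q$-rational cocharacter $\eta_P\in L$ of the center of $M$. Let $\phi^p$ be left invariant under the open compact subgroup $K^p$, and write $G(\A^p_\fin)=P(\A^p_\fin)U$ with $U$ compact. The image of $\eta_P(p)$ in $G(\A^p_\fin)$ lies in the compact group $\eta_P(\prod_{\ell\ne p}\Z_\ell^\times)$. After replacing $\eta_P$ by a multiple, we may therefore assume that it lies in the open subgroup $\bigcap_{k\in U}kK^pk^{-1}$. Put
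$$Q(z,s)=\prod_P\ \prod_{w,w'\in W}\bigl(1-z(w\eta_P)\,s(w'\eta_P)\bigr)\in\cA.$$
The next proposition is the form in which we use the observation of \cite{LV}.

\begin{prop}\label{cusp}
If $q\in Q\cA$ and $f\in\cH_\sigma$, then $R(f^q\otimes\phi^p)$ maps $L^2(Y)$ into $L^2_\cu(Y)$. Consequently it vanishes on the invariant subspace $L^2_\cu(Y)^\perp$.
\end{prop}

\begin{proof}
Fix $P$, and write $G',P',M',N'$ for the groups of points over $\R\times\Q_p$. Let $a\in M'$ and $a^p\in M(\A^p_\fin)$ be the components of $\eta_P(p)$. For $u\in C_c(Y)$, the constant term $v$ of $R(\phi^p)u$ along $P$ is continuous, left invariant under $N(\A)M(\Q)$ and right invariant under $K^p$. Write $y\in G(\A^p_\fin)$ as $nmk$, with $n\in N(\A^p_\fin)$, $m\in M(\A^p_\fin)$ and $k\in U$. For $g\in G'$ we have
$$v(ag,y)=v(ag,mk)=v\bigl(g,m(a^p)^{-1}k\bigr)=v(g,mk)=v(g,y).$$
So $v(\cdot,y)$ is a function on $a^\Z N'\ba G'$, and we must show that $R(f^q)$ annihilates it. The closed subgroup $a^\Z N'$ is unimodular by the product formula. Since $f^q$ has compact support, we may cut off $v(\cdot,y)$, and it suffices to show that $f^q$ annihilates
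$$L^2(a^\Z N'\ba G')=\Ind_{P'}^{G'}L^2(a^\Z\ba M').$$
This is a direct integral of unitarily induced representations $\Ind\tau_\infty\otimes\Ind\tau_p$, where $\tau_\infty\otimes\tau_p$ is an irreducible unitary representation of $M'$ on which $a$ acts trivially.

If $\lambda$ is the infinitesimal character of $\tau_\infty$, then $\eta_P(p)$ acts on $\tau_\infty$ by $p^{\lambda(\eta_P)}$, and every irreducible summand $\pi$ of $\Ind\tau_\infty$ has $\lambda_\pi=\lambda$. We may assume that $\pi\in\Pi_\sigma$ and that $\Ind\tau_p$ has a spherical vector, for otherwise $f^q$ acts by zero. Then $\tau_p$ is a subquotient of the principal series of $M(\Q_p)$ attached to some $s\in\hT$. Hence $\eta_P(p)$ acts on $\tau_p$ by $s(\eta_P)$, and $\Ind\tau_p$ is a subquotient of the principal series of $G(\Q_p)$ attached to $s$. It follows that $f^q$ acts on $\pi\otimes\Ind\tau_p$ as $q(z_\pi,s)\,f\otimes e_p$. But $p^{\lambda(\eta_P)}s(\eta_P)=1$, so $Q(z_\pi,s)=0$.
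\end{proof}

\section{The wave kernel}

Let $\Delta=\nabla^*\nabla$ be the Bochner Laplacian of the homogeneous bundle on $X$ defined by $\sigma$. Its sections are the functions $u\colon G_\infty\to V_\sigma$ with $u(gk)=\sigma(k)^{-1}u(g)$, and $\Delta$ differs from $-\Omega$ by a constant. Let $\cP$ be the algebra of real even functions on $\R$ whose Fourier transform lies in $C_c^\infty(\R)$. Fix $\psi\in\cP$, and let $0<t\le1$.

The operator $\psi(t\sqrt\Delta)$ has a smooth kernel $H_t(g^{-1}g')$ with values in $\End(V_\sigma)$, and $H_t(kgk')=\sigma(k)H_t(g)\sigma(k')$. Put $f_t=\dim\sigma\,\tr H_t$. By Schur orthogonality, $R(f_t)$ acts on sections as this kernel does. Now $\psi(t\sqrt\Delta)$ is a superposition of the wave operators $\cos(t'\sqrt\Delta)$ with $t'=O(t)$. Finite propagation speed \cite{CGT} therefore shows that $f_t\in\cH_\sigma$, that
\begin{equation}\label{supp}
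r=O(t)\quad\text{on }\supp f_t,
\end{equation}
and that
\begin{equation}\label{eigen}
R(f_t)u=\psi(t\sqrt\nu)\,u
\end{equation}
for every smooth section $u$ with $\Delta u=\nu u$, $\nu\ge0$.

Let $\varrho$ be the trace of the spectral measure of $\Delta$ at a point of $X$. Schur orthogonality gives $\|f_t\|^2=\dim\sigma\int\psi(t\sqrt\nu)^2d\varrho(\nu)$. The leading term of the heat kernel on the diagonal is $\int e^{-t\nu}d\varrho(\nu)\sim\dim\sigma\,(4\pi t)^{-d/2}$. By Karamata's theorem,
\begin{equation}\label{mass}
\lim_{t\to0}t^d\|f_t\|^2=\kappa\int_0^\infty\psi(\xi)^2\,d(\xi^d),\qquad
\kappa=\frac{(\dim\sigma)^2}{(4\pi)^{d/2}\,{\mathbf\Gamma}(d/2+1)}.
\end{equation}

\begin{lem}\label{bessel}
If $b$ is a multiplier and $g\in G_\infty$ is not in $K_\infty$, then $(f_t^b*f_t^*)(g)=o(t^{-d})$ as $t\to0$.
\end{lem}

\begin{proof}
The number in question is the inner product of $f_t^b$ with $f_t(g^{-1}\,\cdot\,)$, and it does not change if $g$ is conjugated by $K_\infty$. The connected group $K_\infty$ fixes only the origin of $X$, so the orbit of $gK_\infty$ is infinite. For any $n$ we can thus find $K_\infty$-conjugates $g_1,\dots,g_n$ of $g$ with distinct images in $X$. By (\ref{supp}), the functions $f_t(g_i^{-1}\,\cdot\,)$ have disjoint supports when $t$ is small. Bessel's inequality then gives
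$$n\,|(f_t^b*f_t^*)(g)|^2\le\|f_t^b\|^2\|f_t\|^2\le\|b\|_\infty^2\|f_t\|^4.$$
Since $n$ is arbitrary, the lemma follows from (\ref{mass}).
\end{proof}

Call $x\in G(\A)$ \emph{generic} if the stabilizer of $x_\infty K_\infty\in X$ in $G(\Q)$ is $Z$. The elements of $G(\Q)$ which act trivially on $X$ form a subgroup whose Zariski closure is a proper normal $\Q$-subgroup of $G$, so they lie in $Z$. Each of the countably many other elements fixes only a null set. Hence almost every $x$ is generic.

Fix a generic $x$. For $F\in C_c(G(\A))$, the linear form $\ell_F(u)=R(F)u(x)$ on $L^2(Y)$ is integration against $\sum_{\gamma\in G(\Q)}F(x^{-1}\gamma\,\cdot\,)$. Unfolding gives
\begin{equation}\label{unfold}
\|\ell_F\|^2=\sum_{\gamma\in G(\Q)}(F*F^*)(x^{-1}\gamma x).
\end{equation}

\begin{corollary}\label{bound}
For fixed $q\in\cA$ and $F=f_t^q\otimes\phi^p$ we have $\|\ell_F\|^2\le|Z|\,\|F\|^2+o(t^{-d})$.
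\end{corollary}

\begin{proof}
The function $F*F^*$ is a finite sum of terms $(f_t^b*f_t^*)\otimes\phi'$, where the multipliers $b$ and the functions $\phi'\in C_c^\infty(G(\A_\fin))$ do not depend on $t$. Its support stays in a fixed compact set, so only a fixed finite set of $\gamma$ contributes to (\ref{unfold}). Each $\gamma\in Z$ contributes at most $\|F\|^2$ in absolute value. Lemma \ref{bessel} applies to the others, because $x$ is generic.
\end{proof}

\section{The main result}

By strong approximation, the space $R(e_\sigma)L^2_\cu(Y)^{K_\fin}$ is isomorphic to $H^\Gamma_\cu(\sigma)\otimes V_\sigma^*$. Choose an orthonormal basis $(u_j)$ of it, consisting of components of eigensections of $\Delta$ with eigenvalues $\nu_j\ge0$. For large $T$, the number of $j$ with $\nu_j\le T$ is $\dim\sigma\,N^\Gamma_\cu(T+T_0,\sigma)$, where the constant $T_0$ does not affect any of our limits. Let $\omega_\sigma$ be the character by which $Z$ acts on $V_\sigma$, and put
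$$\omega(\phi)=\sum_{\gamma\in Z}\omega_\sigma(\gamma)\phi(\gamma),\qquad\phi\in C_c^\infty(G(\A_\fin)).$$
We first prove Weyl's law at a point.

\begin{prop}\label{local}
If $\phi\in C_c^\infty(G(\A_\fin))$ is bi-invariant under $K_\fin$ and $x$ is generic, then
$$\lim_{T\to\infty}T^{-d/2}\sum_{\nu_j\le T}|R(\phi)u_j(x)|^2=\kappa\,\omega(\phi*\phi^*).$$
\end{prop}

\begin{proof}
Let $\ell_t$ be the form $\ell_F$ for $F=f_t\otimes\phi$, and let $\ell_t'$ be its restriction to $L^2_\cu(Y)^\perp$. By (\ref{supp}), only $Z$ contributes to (\ref{unfold}) when $t$ is small. Together with (\ref{eigen}) this gives
\begin{equation}\label{split}
\|f_t\|^2\,\omega(\phi*\phi^*)=\|\ell_t\|^2=\sum_j\psi(t\sqrt{\nu_j})^2|R(\phi)u_j(x)|^2+\|\ell_t'\|^2.
\end{equation}

We claim that $t^d\|\ell'_t\|^2\to0$. The function $Q^*(z,s)=\overline{Q(z,\bar s^{-1})}$ belongs to $\cA$, and it equals $\overline{Q(z,s)}$ for $s\in\hT^1$. Choose $\varepsilon>0$ with $\varepsilon|Q|^2\le1$ on $B\times\hT^1$, and put
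$$q_n=(1-\varepsilon QQ^*)^n.$$
Since $1-q_n\in Q\cA$, Proposition \ref{cusp} shows that $\ell'_t$ is also the restriction of $\ell_F$ for $F=f_t^{q_n}\otimes\phi^p$. By Corollary \ref{bound}, (\ref{norm}) and (\ref{mass}),
$$\limsup_{t\to0}t^d\|\ell_t'\|^2\le C\sup_{z\in B}\int_{\hT^1}\bigl(1-\varepsilon|Q(z,s)|^2\bigr)^{2n}d\mu_p(s),$$
with $C$ independent of $n$. For each $z$, the Laurent polynomial $Q(z,\cdot)$ is non-zero, because no $\eta_P$ is zero. It therefore vanishes only on a $\mu_p$-null set. So the integrals, which are continuous in $z$, decrease to $0$ as $n\to\infty$. By Dini's theorem they do so uniformly on $B$, and the claim follows.

It remains to pass to a sharp cutoff. Consider the measures
$$m_t=t^d\sum_j|R(\phi)u_j(x)|^2\,\delta_{t\sqrt{\nu_j}},\qquad m=\kappa\,\omega(\phi*\phi^*)\,d(\xi^d)$$
on $[0,\infty)$. By (\ref{split}), (\ref{mass}) and the claim, $m_t(\psi^2)\to m(\psi^2)$ for every $\psi\in\cP$. Fix $\psi_0\in\cP$ without zeros on $[0,1]$, and apply this to $\psi_0$ and to all products $\psi_0\psi$. As $\cP$ is uniformly dense in the real space $C_0([0,\infty))$, we find that $\psi_0^2m_t\to\psi_0^2m$ vaguely. Since $m$ has no atoms, $m_t([0,1])\to m([0,1])$. This is the assertion, with $T=t^{-2}$.
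\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $e$ be the characteristic function of $K_\fin$ divided by its volume. Since $\sigma$ is trivial on $Z_\Gamma$, we have $\omega(e)=|Z_\Gamma|/\vol(K_\fin)$. By strong approximation, $\vol(Y)=\vol(K_\fin)\vol(\Gamma\ba X)/|Z_\Gamma|$, that is,
\begin{equation}\label{volume}
\kappa\vol(Y)=\dim\sigma\;c_\sigma(\Gamma)\vol(K_\fin)/|Z_\Gamma|.
\end{equation}
Take $\phi=e$ in Proposition \ref{local} and integrate over $x\in Y$. Fatou's lemma gives
$$\dim\sigma\,\liminf_{T\to\infty}\frac{N^\Gamma_\cu(T,\sigma)}{T^{d/2}}\ge\kappa\vol(Y)\,\omega(e)=\dim\sigma\;c_\sigma(\Gamma).$$

For the last assertion we check that $c_S(\Gamma)\le1$. Take an orthonormal basis of the $K_S$-fixed vectors in the Steinberg representation. Its $c(K_S)$ diagonal matrix coefficients, multiplied by $d_S^{1/2}$, are orthonormal in $L^2(G_S)$. Bessel's inequality for the characteristic function of $K_S$ reads $c(K_S)d_S\vol(K_S)^2\le\vol(K_S)$.
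\end{proof}

To get exact asymptotics we add Donnelly's theorem \cite[Theorem 9.1]{Do}: if $\Gamma$ is torsion free, then $\limsup T^{-d/2}N^\Gamma_\cu(T,\sigma)\le c_\sigma(\Gamma)$.

\begin{theo}\label{hecke}
For every $\sigma$ and every $\phi\in C_c^\infty(G(\A_\fin))$ which is bi-invariant under $K_\fin$,
$$\lim_{T\to\infty}T^{-d/2}\sum_{\nu_j\le T}\langle R(\phi)u_j,u_j\rangle=\kappa\vol(Y)\,\omega(\phi).$$
In particular, {\rm(\ref{weyl})} holds whenever $\sigma$ is trivial on $Z_\Gamma$.
\end{theo}

\begin{proof}
Write $\theta_T(\phi)$ for the normalized trace on the left and $\theta(\phi)$ for the right hand side. Neither changes if $K_\fin$ is made smaller, so we may assume that $\Gamma$ is torsion free. By Proposition \ref{local} and Fatou's lemma,
$$\liminf_{T\to\infty}\theta_T(\phi*\phi^*)\ge\theta(\phi*\phi^*)$$
for all $\phi$. Donnelly's bound then gives $\theta_T(e)\to\theta(e)$. Thus $|\theta_T(\phi)|\le\|\phi\|_{L^1}\theta_T(e)$ stays bounded for each $\phi$. Let $l$ be a limit point of $\theta_T(\phi)$ as $T\to\infty$. Applying the inequality to $e+\alpha\phi$, we get
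$$2\re\bigl(\alpha(l-\theta(\phi))\bigr)+O(|\alpha|^2)\ge0\qquad\text{for all }\alpha\in\C.$$
Hence $l=\theta(\phi)$.
\end{proof}

Finally let $S$ be a finite non-empty set of primes, and suppose that $K_\fin=K_SK^S$ with $K_S\subset G_S$ and $K^S\subset G(\A_\fin^S)$. Let $N^\Gamma_\cu(T,\sigma,S)$ be the part of $N^\Gamma_\cu(T,\sigma)$ coming from non-trivial cuspidal representations whose component at $S$ is the Steinberg representation. Let $Z^S\supset Z_\Gamma$ be the group of elements of $Z$ whose image in $G(\A^S_\fin)$ lies in $K^S$.

\begin{corollary}\label{steinberg}
If $\sigma$ is trivial on $Z^S$, then
$$\lim_{T\to\infty}\frac{N^\Gamma_\cu(T,\sigma,S)}{T^{d/2}}=[Z^S:Z_\Gamma]\,c_S(\Gamma)\,c_\sigma(\Gamma).$$
For all other $\sigma$ the limit is $0$.
\end{corollary}

\begin{proof}
Let $f_S$ be the product of the Euler--Poincar\'e functions of the almost simple factors of $G_S$, with the sign chosen so that its trace on the Steinberg representation is $1$. By \cite[Theorem $2'$]{Ko}, any other irreducible unitary representation on which $f_S$ has non-zero trace is trivial on a non-compact factor of $G_S$. Such representations have Plancherel measure zero. As the Steinberg representation has trivial central character, it follows that $f_S(\gamma)=d_S$ for $\gamma\in Z$. By strong approximation, the only automorphic representation which is trivial on a non-compact factor is the trivial one.

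Let $e^S$ be the characteristic function of $K^S$ divided by its volume. Apply Theorem \ref{hecke} to $\phi=c(K_S)f_S\otimes e^S$, at a level under which $\phi$ is bi-invariant. The sum on the left is $\dim\sigma\,N^\Gamma_\cu(T+T_0,\sigma,S)+O(1)$, and
$$\omega(\phi)=\frac{c(K_S)\,d_S}{\vol(K^S)}\sum_{\gamma\in Z^S}\omega_\sigma(\gamma).$$
The corollary now follows from (\ref{volume}).
\end{proof}

{\bf Remarks.} 1) If $Z^S=Z_\Gamma$, for example if $K_S$ contains the center of $G_S$, then Corollary \ref{steinberg} is \cite[Theorem 4.2]{LM}. (In the arXiv version, the factor $\dim\sigma$ appears in the proof of that theorem but not in its statement.) In general one has to use $Z^S$ in place of $Z_\Gamma$. For instance, let $G=\SL(2)$, $S=\{3,5\}$, and let $\Gamma$ be the principal congruence subgroup of level $15$. Then $Z_\Gamma=\{1\}$ but $-1\in Z^S$, and no form of odd weight is Steinberg at $S$. By Theorem \ref{main}, the weak Weyl law holds as stated in these cases too.

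2) The argument gives no remainder term. It also gives no bound for the residual spectrum, since it controls the non-cuspidal spectrum only at one point at a time.

\end{document}
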